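\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{notation}[theorem]{\sc Notation}
\newtheorem{example}[theorem]{\sc Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{claim}[theorem]{}

\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\id}{\mathrm{id}}

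\begin{document}
\title{Exact module categories over bosonizations and small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the bosonization of a finite-dimensional Nichols algebra of diagonal type by a group algebra with an arbitrary reassociator. Using the fundamental theorem and the structure of dual quasi-bialgebras with a projection, we show that its indecomposable exact module categories correspond bijectively to certain cleft algebras over its reflections. As an application we classify, explicitly and without repetitions, the indecomposable exact module categories over the small quantum group $u_q(\g)$ and over its Borel subalgebra. Here $\g$ is any simple Lie algebra and $q$ has odd order greater than $7$, prime to $3$ in type $G_2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\C$ be a finite tensor category. The representations of $\C$ are its exact module categories, introduced by Etingof and Ostrik in \cite{EO}. If $\C=\Rep H$ for a Hopf algebra $H$, they come from $H$-comodule algebras, see \cite{AM}. Thus their classification is a common framework for the study of coideal subalgebras, Galois objects and Drinfeld twists of $H$.

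Outside the semisimple case few classifications are available. Taft algebras and finite supergroups were treated in \cite{EO}. Mombelli developed a lifting method for comodule algebras and applied it to $u_q(\mathfrak{sl}_2)$ and to quantum linear spaces \cite{Mo1,Mo2}. An explicit list for $u_q(\mathfrak{sl}_2)$ appears in \cite{NSS}, and pointed Hopf algebras over $\mathbb S_3$ and $\mathbb S_4$ are considered in \cite{GM}. In higher rank, Negron classified the twists of the small quantum Borel algebras \cite{Ne}. As far as we know, the exact module categories over $u_q(\g)$ have not been determined for any simple $\g\neq\mathfrak{sl}_2$. The lifting method would require presentations of all the graded comodule subalgebras of $\gr u_q(\g)$, followed by the computation of their deformations.

In \cite{AP}, Ardizzoni and Pavarin use the fundamental theorem to make the functor of coinvariants monoidal on Hopf bimodules, and they show that a dual quasi-bialgebra which projects onto one with a preantipode is a bosonization. We apply these ideas to the bimodules over a quantum line inside a pointed tensor category. The dual category so obtained has a projection, hence it is again given by a bosonization. Passing to it enlarges every comodule algebra in which the quantum line is missing. After finitely many steps nothing is missing, and only a cleft algebra has to be described.

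Our purpose is to turn this procedure into a classification. Let $B$ be a finite-dimensional Nichols algebra of diagonal type over a dual quasi-bialgebra $\Bbbk^\omega G$. We prove that the indecomposable exact module categories over the category of $B\#\Bbbk^\omega G$-comodules are parametrized by the pairs made of a chamber of the root system of $B$ and a conjugacy class of \emph{positive} cleft algebras over the corresponding reflection of $B$. This applies, in particular, to every finite-dimensional pointed Hopf algebra with abelian group. For $u_q(\g)$ we list the positive algebras. The resulting data are two elements of the Weyl group, a subgroup of the finite torus with a $2$-cocycle, linking parameters along a partial isometry of the Dynkin diagram, and root vector parameters. We do not compute the positive algebras for other Nichols algebras, nor do we single out the members of our list which come from twists.

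Several ingredients have well-known antecedents. Reflections are due to Heckenberger \cite{He}. Their interpretation as partial dualizations and Morita equivalences is developed, for Hopf algebras, in \cite{HS2,BLS,LP,Li}, and reflections over dual quasi-Hopf algebras are studied in \cite{LL}. We prove the version that we need, which keeps track of filtrations. Proposition \ref{pro:chamber} is modelled on the classification of graded coideal subalgebras in \cite{HS1}, and the computation of cleft algebras follows the pattern of \cite{AS,Mas}. The shape of the answer was suggested by the Lagrangian subalgebras of $\g\oplus\g$, see \cite{Ka,EL}, and by Bia{\l}ynicki-Birula decompositions.

\medskip

We now describe the content of each section.

Section \ref{S1} fixes the notation and collects the known results that we use.

In Section \ref{S2} we introduce standard and positive algebras. Lemma \ref{lem:canonical} attaches a canonical standard algebra to the algebra of a module category.

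In Section \ref{S3} we realize a reflection as a monoidal equivalence (Theorem \ref{teo:reflection}) and follow its effect on algebras (Proposition \ref{pro:Psi} and Lemma \ref{lem:socle}).

Section \ref{S4} is devoted to the general classification, Theorem \ref{teo:main}.

In Section \ref{S5} we deal with small quantum groups. The explicit list is given in Theorem \ref{teo:uq}.

\section{Preliminaries}\label{S1}

\begin{notation}
The base field $\Bbbk$ is algebraically closed of characteristic zero. We fix a finite group $G$ and a normalized $3$-cocycle $\omega$, and write $\Bbbk^\omega G$ for the associated dual quasi-bialgebra. Let $\V$ and $\Z$ be its categories of finite-dimensional left comodules and Yetter-Drinfeld modules. The simple objects of $\V$ are the lines $\Bbbk_h$, $h\in G$, and $\Z$ is the center of $\V$, with half-braidings $c_{X,Z}:X\otimes Z\to Z\otimes X$. Both categories are semisimple. We omit the associativity constraints, which multiply tensors of $G$-homogeneous vectors by nonzero scalars. Our reference for tensor categories is \cite{EGNO}.
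\end{notation}

\subsection{Bosonizations}

Given a bialgebra $R$ in $\Z$, we denote by ${}^R\V$ the category of left $R$-comodules $(M,\delta)$ in $\V$. The coaction on $M\otimes N$ is obtained from $\delta\otimes\delta$ by applying $c_{M,R}$ and the product of $R$. This is the monoidal category of finite-dimensional comodules over the bosonization $R\#\Bbbk^\omega G$.

By \cite[Section 5]{AP}, if $\sigma:H\to H'$ and $\pi:H'\to H$ are morphisms of dual quasi-bialgebras with $\pi\sigma=\id$, and $H$ has a preantipode, then $H'\cong R\#H$, where $R$ is the bialgebra of coinvariants. We use this result in the following form.

\begin{lemma}\label{lem:projection}
Let $\mathcal D$ be a finite abelian $\Bbbk$-linear monoidal category. Let $\Omega:\mathcal D\to\V$ be an exact faithful monoidal functor with a monoidal section $J$. Then $\mathcal D\simeq{}^R\V$ for a bialgebra $R$ in $\Z$, in such a way that $\Omega$ forgets the coaction and $J$ equips an object with the trivial coaction. Moreover $R\#\Bbbk^\omega G=\End(\Omega)^*$ as coalgebras, where $\Omega$ is regarded as a functor to vector spaces.
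\end{lemma}

\begin{proof}
By reconstruction \cite{Maj}, $H'=\End(\Omega)^*$ is a dual quasi-bialgebra whose category of comodules is $\mathcal D$. The functors $\Omega$ and $J$ induce morphisms $\pi:H'\to\Bbbk^\omega G$ and $\sigma:\Bbbk^\omega G\to H'$ with $\pi\sigma=\id$. Since $G$ is a group, $\Bbbk^\omega G$ has a preantipode, and the result above applies.
\end{proof}

\subsection{Nichols algebras of diagonal type}

Let $V=V_1\oplus\dots\oplus V_\theta$ be a sum of one-dimensional objects of $\Z$ whose Nichols algebra $B$ is finite-dimensional. Let $\Lambda=\mathbb Z^\theta$, with basis $\epsilon_1,\dots,\epsilon_\theta$. For $\gamma=\sum n_i\epsilon_i$ set $Z_\gamma=\bigotimes V_i^{\otimes n_i}$. For a $\Lambda$-graded space $X$ put $\ch X=\sum\dim X(\gamma)e^\gamma$.

As $\Lambda$ is free, the pull-back of the associativity constraint along $\gamma\mapsto Z_\gamma$ is trivial, and the braiding is given by a bicharacter of $\Lambda$. Hence the ordinary theory of Nichols algebras of diagonal type applies, see \cite{He,HS2}. It provides a finite set of roots $\Delta=-\Delta\subset\Lambda$, integers $N_\beta=N_{-\beta}\geq2$, and a family of subsets $\Pi\subset\Delta$, which we call \emph{chambers}, with the following properties.
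\begin{itemize}
\item $\Delta=\Pi\sqcup-\Pi$, and $\Pi$ lies in the $\mathbb N$-span of a unique basis of $\Lambda$ contained in $\Pi$. The members of this basis are the \emph{simple roots} of $\Pi$. The $\epsilon_i$ are the simple roots of a chamber $\Delta_+$.
\item If $\beta$ is a simple root of $\Pi$, then $r_\beta\Pi=(\Pi\setminus\{\beta\})\cup\{-\beta\}$ is a chamber. All chambers are obtained from $\Delta_+$ by iterating such reflections.
\item Let $B_\Pi$ be the Nichols algebra of the sum of the $Z_\beta$, for $\beta$ simple in $\Pi$. Graded by $\deg Z_\beta=\beta$, it satisfies
\begin{equation}\label{eq:PBW}
\ch B_\Pi=\prod_{\beta\in\Pi}[\beta],\qquad\text{where }[\beta]=1+e^\beta+\dots+e^{(N_\beta-1)\beta}.
\end{equation}
\end{itemize}
Each $B_\Pi(\gamma)$ is a sum of copies of $Z_\gamma$. We set $\C_\Pi={}^{B_\Pi}\V$ and $\C=\C_{\Delta_+}={}^B\V$. These are finite tensor categories with simple objects $\Bbbk_h$. The socle of $X\in\C_\Pi$ is $\soc X=\{x\mid\delta(x)=1\otimes x\}$.

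\begin{claim}
\textbf{Gradings and filtrations.} We fix once and for all a total order on the group $\Lambda$ such that all $\epsilon_i$ are positive. An object $X\in\C_\Pi$ is \emph{graded} if it is given a decomposition $X=\bigoplus_{\gamma\in\Lambda}X(\gamma)$ in $\V$ for which $\delta$ preserves degrees. A \emph{filtration} is a family $X_{\leq\gamma}=\bigoplus_{\eta\leq\gamma}X(\eta)$, arising from some decomposition in $\V$, such that
\[
\delta(X_{\leq\gamma})\subseteq\sum_\eta B_\Pi(\eta)\otimes X_{\leq\gamma-\eta}.
\]
Then $\gr X$ is a graded object. Graded and filtered algebras and bimodules are defined accordingly. Note that $B_\Pi$ has components of negative degree unless $\Pi=\Delta_+$.
\end{claim}

\subsection{Module categories}

By a \emph{twisted group algebra} we mean an algebra $D$ in $\V$ whose nonzero $G$-homogeneous components are one-dimensional, and in which a product of nonzero homogeneous elements is nonzero. Thus $D=\Bbbk_\psi F$, where $F\leq G$ and $\psi$ is a $2$-cochain trivializing $\omega$ on $F$.

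We call an algebra $A$ in $\C_\Pi$ \emph{reduced} if it is a simple object of the category $(\C_\Pi)_A$ of its right modules. Its \emph{conjugates} are the algebras isomorphic to $\Bbbk_h\otimes A\otimes\Bbbk_h^*$ for some $h\in G$.

\begin{lemma}\label{lem:reduced}
The assignment $A\mapsto(\C_\Pi)_A$ is a bijection from the conjugacy classes of reduced algebras to the equivalence classes of indecomposable exact left $\C_\Pi$-module categories. The socle of a reduced algebra is a twisted group algebra.
\end{lemma}

\begin{proof}
An indecomposable exact module category is equivalent to $(\C_\Pi)_A$, where $A$ is the internal endomorphism algebra of any simple object \cite[Section 7.10]{EGNO}. This $A$ is reduced. Conversely, a reduced algebra is a simple algebra, and simple algebras in a finite tensor category are exact by the main theorem of \cite{CST}. In the Hopf case this goes back to \cite{Sk,AM}.

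Let $A$ be reduced. Every simple $A$-module receives a nonzero map from some simple module $\Bbbk_h\otimes A$, so it is isomorphic to it. Hence $(\C_\Pi)_A$ is indecomposable, and the internal endomorphism algebras of its simple objects are the conjugates of $A$. This proves the first assertion. The second one follows from Schur's lemma and $\Hom(\Bbbk_h,A)=\Hom_A(\Bbbk_h\otimes A,A)$.
\end{proof}

\section{Standard and positive algebras}\label{S2}

\begin{definition}
A graded algebra in $\C_\Pi$ is \emph{standard} if its socle is a twisted group algebra concentrated in degree $0$.
\end{definition}

Given a twisted group algebra $D$, let $B_\Pi\#D$ be the object $B_\Pi\otimes D$ with coaction on the first factor and with the product defined by means of $c_{D,B_\Pi}$. It is a standard algebra with socle $D$.

\begin{lemma}\label{lem:standard}
Let $A$ be a standard algebra in $\C_\Pi$ with socle $D$. Then $A$ embeds in $B_\Pi\#D$ as a graded algebra in $\C_\Pi$. If $A(\beta)\neq0$ for every simple root $\beta$ of $\Pi$, the embedding is an isomorphism.
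\end{lemma}

\begin{proof}
Choose a graded projection $p:A\to D$ in $\V$. The graded comodule map $\iota=(\id\otimes p)\delta:A\to B_\Pi\otimes D$ is injective on the socle, hence injective. Therefore $A(0)=D$, and all degrees of $A$ lie in the $\mathbb N$-span of the simple roots of $\Pi$. It follows that $p$, and so $\iota$, is multiplicative.

For $\beta$ simple, $Z_\beta\otimes D$ is a simple right $D$-module in $\V$. Thus $A(\beta)\neq0$ implies $\iota(A(\beta))=Z_\beta\otimes D$. These spaces and $D$ generate $B_\Pi\#D$.
\end{proof}

\begin{lemma}\label{lem:canonical}
\begin{itemize}
\item[1)] A filtered algebra $A$ in $\C_\Pi$ such that $\gr A$ is standard is reduced.
\item[2)] Every reduced algebra $A$ in $\C$ has exactly one filtration such that $\gr A$ is standard.
\end{itemize}
\end{lemma}

\begin{proof}
1) A nonzero submodule of $A$ contains a nonzero $G$-homogeneous element $a\in\soc A$. The symbol of $a$ is a $G$-homogeneous element of $\soc\gr A$. By Lemma \ref{lem:standard}, left multiplication by this symbol is injective on $\gr A$. Hence $aA=A$.

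2) Set $A_{\leq\gamma}=\delta^{-1}(B_{\leq\gamma}\otimes A)$. Since $\delta$ is multiplicative and coassociative, this makes $A$ a filtered algebra. As $B$ has no negative degrees, $A_{<0}=0$ and $A_{\leq0}=\soc A$. If $a$ has filtration degree exactly $\gamma>0$, then $\delta(a)$ has a nonzero component in $B(\gamma)\otimes A_{\leq0}$, so the symbol of $a$ is not in the socle. Thus $\soc\gr A=\soc A$ lies in degree $0$, and $\gr A$ is standard by Lemma \ref{lem:reduced}.

Now take any filtration with standard associated graded algebra, and let $a$ have degree exactly $\gamma$. Lemma \ref{lem:standard} gives $A_{<0}=0$, whence $\delta(a)\in B_{\leq\gamma}\otimes A$. By the injectivity of $\iota$, the component of $\delta(a)$ in $B(\gamma)\otimes A$ is nonzero. So this filtration is the previous one.
\end{proof}

\begin{definition}
An algebra $A$ in $\C_\Pi$ is \emph{positive} if it admits a filtration such that $\gr A\cong B_\Pi\#D$ for some twisted group algebra $D$.
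\end{definition}

Positive algebras are reduced, and their conjugates are positive. The next lemma shows that they are cleft, and that nothing is deformed in negative degrees.

\begin{lemma}\label{lem:lift}
Let $A$ be a filtered algebra in $\C_\Pi$ with $\gr A=B_\Pi\#D$.
\begin{itemize}
\item[1)] There is an isomorphism of filtered comodules $\iota:A\to B_\Pi\otimes D$ such that $\gr\iota=\id$ and $\iota(1)=1\otimes1$.
\item[2)] Let $K\subseteq B_\Pi$ be a graded subalgebra in $\C_\Pi$ whose nonzero degrees are all negative. Then $j:K\to A$, $j(k)=\iota^{-1}(k\otimes1)$, is a morphism of filtered algebras.
\end{itemize}
\end{lemma}

\begin{proof}
1) Split the filtration of $A$ in $\V$, with $1\in A(0)$, and let $p:A\to A(0)\cong D$ be the projection. Then $\iota=(\id\otimes p)\delta$ is a filtered comodule map with $\gr\iota=\id$.

2) Let $k,k'\in K$ be homogeneous. Unless both are scalars, $j(k)j(k')$ lies in $A_{<0}$, on which $p$ vanishes. Thus $p(j(k)j(k'))=\varepsilon(k)\varepsilon(k')1$. Since $j$ and the product of $A$ are colinear, we obtain
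\[
\iota\big(j(k)j(k')\big)=(\id\otimes\varepsilon\otimes\varepsilon)\,\delta_{K\otimes K}(k\otimes k')\otimes1=kk'\otimes1.\qedhere
\]
\end{proof}

\section{Reflections as monoidal equivalences}\label{S3}

In this section $\beta$ is a simple root of a chamber $\Pi$, and $\Pi'=r_\beta\Pi$. Write $Z_\beta=\Bbbk x$ and $N=N_\beta$, and let $S=\bigoplus_{n<N}\Bbbk x^n$ be the quantum line generated by $x$. It is a Hopf subalgebra and a Hopf quotient of $B_\Pi$, and a reduced algebra in $\C_\Pi$. Let $\mathcal D$ be the monoidal category of $S$-bimodules in $\C_\Pi$, with tensor product $\otimes_S$.

For $M\in\C_\Pi$, the component $M\to\Bbbk x\otimes M$ of the coaction defines an operator $\partial$ on $M$. It is a twisted derivation on tensor products, and $\partial^N=0$. For $0<n<N$, the element $\partial(x^n)$ is a nonzero multiple of $x^{n-1}$. The kernel $\Omega(M)=\ker\partial$ is the object of $S$-coinvariants of $M$. We begin with the fundamental theorem in this setting, cf.\ \cite[Section 4]{AP}.

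\begin{lemma}\label{lem:fundamental}
For every $M\in\mathcal D$, the right action $\Omega(M)\otimes S\to M$ is bijective. The functor $\Omega:\mathcal D\to\V$ is exact, faithful and monoidal, and it has a monoidal section $J$.
\end{lemma}

\begin{proof}
The action commutes with $\partial$, so its kernel is stable under this nilpotent operator. The kernel of $\partial$ on $\Omega(M)\otimes S$ is $\Omega(M)\otimes1$, on which the action is injective. Hence the action is injective. It is onto because $\partial^N=0$ gives $\dim M\leq N\dim\Omega(M)$. In particular $\Omega$ is exact and faithful.

We get $M\otimes_SM'\cong\Omega(M)\otimes M'$. Therefore the canonical map $\Omega(M)\otimes\Omega(M')\to\Omega(M\otimes_SM')$ is injective, and it is bijective by a dimension count. These maps are compatible with the associativity constraints. Finally, put $J(X)=X\otimes S$ for $X\in\V$, with the left action transported along the colinear isomorphism $c_{X,S}$. Then $J$ is monoidal and $\Omega J(X)=X$.
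\end{proof}

\begin{theorem}\label{teo:reflection}
The functor $\Omega$ lifts to a monoidal equivalence $\mathcal D\to\C_{\Pi'}$ which sends $J(\Bbbk_h)$ to $\Bbbk_h$. It induces equivalences on graded and on filtered objects, and it commutes with $\gr$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:fundamental} and \ref{lem:projection}, $\mathcal D\simeq{}^R\V$ for a bialgebra $R$ in $\Z$. We identify $R$ in three steps.

\emph{The grading.} Set $H=B_\Pi\#\Bbbk^\omega G$, so that the objects of $\C_\Pi$ are the modules over the graded algebra $H^*$. The forgetful functor from $\mathcal D$ to vector spaces is represented by the graded bimodule $S\otimes H^*\otimes S$. Its endomorphism algebra $E$ is generated by $H^*$ and by the left and right multiplications by $x$. It is therefore graded, with
\[
\ch E=|G|\,[\beta]^2\prod_{\gamma\in\Pi}[-\gamma].
\]
Ordinary, graded and filtered objects of $\mathcal D$ are the same as ordinary, graded and filtered $E$-modules.

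Let $t\in E(0)$ be the natural projection $M\to\Omega(M)$ along $Mx$. Then $\End(\Omega)=tEt$. By the decomposition $M=\bigoplus_n\Omega(M)x^n$, the algebra $E$ is a matrix algebra over $tEt$ with homogeneous matrix units, and $\ch E=[\beta][-\beta]\ch(tEt)$. Consequently $\Omega$ is an equivalence on graded and on filtered modules, and it commutes with $\gr$.

The monoidal structure of $\Omega$ preserves degrees. Hence $(tEt)^*=R\#\Bbbk^\omega G$ is a graded dual quasi-bialgebra, with $\Bbbk^\omega G$ in degree $0$, and $R$ is a graded bialgebra. Dualizing the formula for $\ch(tEt)$ and using \eqref{eq:PBW}, we find
\begin{equation}\label{eq:chR}
\ch R=\frac{[-\beta]}{[\beta]}\ch B_\Pi=\ch B_{\Pi'}.
\end{equation}

\emph{The Yetter-Drinfeld structure.} Consider the graded bimodule $M=S\otimes B_\Pi\otimes S$. Its actions and its coaction are morphisms in $\Z$, and $M(\gamma)$ is a sum of copies of $Z_\gamma$. The same description then holds for the components of $\Omega(M)$. By naturality, for $X\in\V$ the half-braiding $c_{X,M}$ is an isomorphism $J(X)\otimes_SM\to M\otimes_SJ(X)$ in $\mathcal D$. So $c_{X,\Omega(M)}$ is $R$-colinear, which means that the $R$-coaction of $\Omega(M)$ is a morphism in $\Z$. Hence the coefficient map $\Omega(M)\otimes\Omega(M)^*\to R$ is a graded morphism in $\Z$.

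Every bimodule $M'$ is a quotient of $S\otimes M'\otimes S$, and $M'$ embeds in $\C_\Pi$ into a sum of objects $B_\Pi\otimes\Bbbk_h$. Thus $M'$ is a subquotient of a sum of bimodules $M\otimes_SJ(\Bbbk_h)$, and the coefficient map is onto. We conclude that $R(\gamma)$ is a sum of copies of $Z_\gamma$.

\emph{Conclusion.} By \eqref{eq:chR}, the height with respect to the simple roots of $\Pi'$ makes $R$ a connected $\mathbb N$-graded bialgebra. Its component of degree one is the sum of the $Z_\gamma$, for $\gamma$ simple in $\Pi'$. The subalgebra generated by this component maps onto $B_{\Pi'}$, and $\dim R=\dim B_{\Pi'}$. So $R\cong B_{\Pi'}$.
\end{proof}

For an algebra $A$ in $\C_\Pi$, let $\widetilde A=S\otimes A\otimes S^*$ be the internal endomorphism algebra of the right $A$-module $S\otimes A$. Left multiplication gives algebra maps $S\to S\otimes S^*\to\widetilde A$, so that $\widetilde A$ is an algebra in $\mathcal D$. We set
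\[
\Psi_\beta(A)=\Omega(\widetilde A)\in\C_{\Pi'}.
\]

\begin{proposition}\label{pro:Psi}
\begin{itemize}
\item[1)] $\Psi_\beta$ is an equivalence from the category of algebras in $\C_\Pi$ to the category of algebras $A'$ in $\C_{\Pi'}$ endowed with an algebra map $\Psi_\beta(\Bbbk)\to A'$. The same holds for graded and for filtered algebras. Moreover $\Psi_\beta$ commutes with $\gr$, and $\ch\Psi_\beta(A)=[-\beta]\ch A$ if $A$ is graded.
\item[2)] There is a bijection between the equivalence classes of indecomposable exact module categories over $\C_\Pi$ and over $\C_{\Pi'}$ which sends $(\C_\Pi)_A$ to $(\C_{\Pi'})_{\Psi_\beta(A)}$.
\end{itemize}
\end{proposition}

\begin{proof}
1) The algebra $T=S\otimes S^*$ is Morita equivalent to $\Bbbk$ in $\C_\Pi$. Hence $X\mapsto S\otimes X\otimes S^*$ is a monoidal equivalence from $\C_\Pi$ to the category of $T$-bimodules, with quasi-inverse $Y\mapsto S^*\otimes_TY\otimes_TS$. So algebras in $\C_\Pi$ correspond to algebras under $T$. These are the same as algebras in $\mathcal D$ under $T$, and Theorem \ref{teo:reflection} applies.

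Concerning gradings and filtrations, note that $T$ has a basis of homogeneous matrix units. Thus $\widetilde A=S\otimes A\otimes S^*$ is recovered from its corner $A$, cut out by an idempotent of degree $0$, compatibly with gradings, filtrations and products. Likewise $\widetilde A=\Omega(\widetilde A)\otimes S$, and the product of $\widetilde A$ is determined by that of $\Omega(\widetilde A)$ and by the actions of $S$. So one of the three algebras $A$, $\widetilde A$, $\Omega(\widetilde A)$ is graded or filtered exactly when the others are, and $\gr$ is respected. Finally $[\beta]\ch\Omega(\widetilde A)=\ch\widetilde A=[\beta][-\beta]\ch A$.

2) The category $\mathcal D$ is the dual of $\C_\Pi$ with respect to the indecomposable exact module category $(\C_\Pi)_S$. By \cite[Theorem 7.12.11]{EGNO}, passing to left $S$-modules is a bijection on indecomposable exact module categories. It sends $(\C_\Pi)_A\simeq(\C_\Pi)_{\widetilde A}$ to $\mathcal D_{\widetilde A}$.
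\end{proof}

\begin{lemma}\label{lem:socle}
Let $A$ be a graded algebra in $\C_\Pi$. There is an embedding of graded algebras $\soc A\to\soc\Psi_\beta(A)$ in $\V$. If $A$ is standard and $A(\beta)=0$, it is an isomorphism, and so $\Psi_\beta(A)$ is standard.
\end{lemma}

\begin{proof}
For $X\in\V$ we have $J(X)\cong S\otimes X$ as left $S$-modules. Therefore
\[
\Hom(X,\Psi_\beta(A))=\Hom_{\mathcal D}(J(X),\widetilde A)=\Hom_{S,A}(X\otimes S\otimes A,S\otimes A)=\Hom(X,S\otimes A).
\]
This identifies $\soc\Psi_\beta(A)$ with $\soc(S\otimes A)$, compatibly with the gradings. In the third space the product is given by composition. An element $f:X\to A$ of $\soc A$ gives rise to the map
\[
X\otimes S\otimes A\xrightarrow{\ c_{X,S}\ }S\otimes X\otimes A\xrightarrow{\ f\ }S\otimes A\otimes A\longrightarrow S\otimes A.
\]
This assignment is multiplicative, by the naturality of $c$ and the hexagon axiom. It corresponds to the inclusion $1\otimes\soc A\subseteq\soc(S\otimes A)$.

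Assume now that $A$ is standard and $A(\beta)=0$. Let $v=\sum_{i\leq n}x^i\otimes a_i$ be a homogeneous element of $\soc(S\otimes A)$, with $a_n\neq0$. Passing to the quotient by $\bigoplus_{i<n}\Bbbk x^i\otimes A$, we see that $a_n\in\soc A$. So $v$ has degree $n\beta$. If $n\geq1$, then $a_{n-1}\in A(\beta)=0$, and the component of $\partial v$ in $x^{n-1}\otimes A$ is a nonzero multiple of $x^{n-1}\otimes a_n$. This contradicts $\partial v=0$. Hence $n=0$, as required.
\end{proof}

\section{The main result: the classification}\label{S4}

\begin{claim}\label{claim:path}
Every chamber $\Pi$ is reached by a path
\[
\Delta_+=\Pi_0,\ \Pi_1,\ \dots,\ \Pi_n=\Pi,\qquad\Pi_k=r_{\beta_k}\Pi_{k-1},\qquad\beta_k\in\Delta_+.
\]
Indeed, suppose that $\Pi_k\subseteq\Delta_+\cup\Pi$ and $\Pi_k\neq\Pi$. Then some simple root of $\Pi_k$ does not belong to $\Pi$, and so it lies in $\Delta_+$. Reflecting it preserves the inclusion and enlarges $\Pi_k\cap\Pi$. Along any such path, $\beta_1,\dots,\beta_n$ are the distinct elements of $\Delta_+\setminus\Pi$.

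We fix one path for each $\Pi$ and set $\Psi_\Pi=\Psi_{\beta_n}\cdots\Psi_{\beta_1}$. For a reduced algebra $A$ in $\C_\Pi$, we denote by $\mathcal M(\Pi,A)$ the $\C$-module category which corresponds to $(\C_\Pi)_A$ through Proposition \ref{pro:Psi}, applied along this path. We also put
\[
h_\Pi=\prod_{\beta\in\Delta_+\cap\Pi}[\beta].
\]
The polynomial $h_\Pi$ determines $\Pi$. In fact, its least nonzero exponent is the least element $\beta$ of $\Delta_+\cap\Pi$, and one can divide by $[\beta]$ and continue.
\end{claim}

\begin{proposition}\label{pro:chamber}
\begin{itemize}
\item[1)] Let $A$ be a standard algebra in $\C$ with socle $D$. There is a chamber $\Pi$ such that $\ch A=(\dim D)\,h_\Pi$ and $\Psi_\Pi(A)\cong B_\Pi\#D$.
\item[2)] For every chamber $\Pi$, the algebra $\Psi_\Pi(\Bbbk)$ is a graded subalgebra of $B_\Pi$ in $\C_\Pi$ whose nonzero degrees are all negative.
\end{itemize}
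\end{proposition}

\begin{proof}
1) Start from $A_0=A$ in the chamber $\Delta_+$. As long as the current chamber has a simple root $\gamma_k$ with $A_{k-1}(\gamma_k)=0$, reflect at $\gamma_k$ and set $A_k=\Psi_{\gamma_k}(A_{k-1})$. By Lemma \ref{lem:socle} each $A_k$ is standard with socle $D$, and
\[
\ch A_k=\ch A\cdot[-\gamma_1]\cdots[-\gamma_k].
\]
We claim that $\gamma_k\in\Delta_+$. Otherwise, by induction, $\gamma_k=-\gamma_j$ for some $j<k$. Then $e^{\gamma_k}$ would occur in $\ch A_{k-1}$, which is not the case. So the $\gamma_k$ are distinct elements of $\Delta_+$, and the process stops in some chamber $\Pi$. By Lemma \ref{lem:standard} the last algebra is $B_\Pi\#D$. Comparing characters by means of \eqref{eq:PBW}, we obtain $\ch A=(\dim D)\,h_\Pi$.

Now follow the fixed path $\beta_1,\dots,\beta_n$ of $\Pi$. After $k-1$ steps the character is
\[
(\dim D)\,h_\Pi\,[-\beta_1]\cdots[-\beta_{k-1}].
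\]
All the roots occurring in this product belong to $\Pi_{k-1}\setminus\{\beta_k\}$. As $\beta_k$ is simple in $\Pi_{k-1}$, the coefficient of $e^{\beta_k}$ is zero. Thus Lemma \ref{lem:socle} applies at every step, and $\Psi_\Pi(A)$ is standard with socle $D$. Its character is that of $B_\Pi\#D$, and we conclude by Lemma \ref{lem:standard}.

2) The same argument, with $(\dim D)\,h_\Pi$ replaced by $1$, shows that $\Psi_\Pi(\Bbbk)$ is standard with socle $\Bbbk$ and character $[-\beta_1]\cdots[-\beta_n]$. Apply Lemma \ref{lem:standard} again.
\end{proof}

\begin{theorem}\label{teo:main}
Let $B$ be a finite-dimensional Nichols algebra of a sum of one-dimensional Yetter-Drinfeld modules over $\Bbbk^\omega G$, and let $\C$ be the category of finite-dimensional comodules over $B\#\Bbbk^\omega G$. Then
\[
(\Pi,A)\longmapsto\mathcal M(\Pi,A)
\]
is a bijection from the set of pairs consisting of a chamber $\Pi$ and a conjugacy class of positive algebras $A$ in $\C_\Pi$, to the set of equivalence classes of indecomposable exact module categories over $\C$.
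\end{theorem}

\begin{proof}
The map is well defined by Lemmas \ref{lem:canonical} and \ref{lem:reduced}.

\emph{Surjectivity.} An indecomposable exact module category is equivalent to $\C_{\overline A}$ for a reduced algebra $\overline A$. Give $\overline A$ the filtration of Lemma \ref{lem:canonical}, and let $\Pi$ be the chamber attached to $\gr\overline A$ by Proposition \ref{pro:chamber}. Then $A=\Psi_\Pi(\overline A)$ is filtered, with $\gr A\cong\Psi_\Pi(\gr\overline A)\cong B_\Pi\#D$. So $A$ is positive and $\C_{\overline A}\simeq\mathcal M(\Pi,A)$.

\emph{Injectivity.} Let $A$ be positive in $\C_\Pi$, and choose a filtration with $\gr A=B_\Pi\#D$. By Proposition \ref{pro:chamber} and Lemma \ref{lem:lift}, there is a morphism of filtered algebras $\Psi_\Pi(\Bbbk)\to A$.

Restrict this morphism to $\Psi_{\beta_n}(\Bbbk)$. By Proposition \ref{pro:Psi}, we get $A\cong\Psi_{\beta_n}(A')$ for a filtered algebra $A'$, and the morphism comes from a filtered algebra map $\Psi_{\beta_{n-1}}\cdots\Psi_{\beta_1}(\Bbbk)\to A'$. Iterating, we find a filtered algebra $\overline A$ in $\C$ such that $A\cong\Psi_\Pi(\overline A)$ as filtered algebras.

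Then $\Psi_\Pi(\gr\overline A)\cong B_\Pi\#D$. By Lemma \ref{lem:socle}, the socle of $\gr\overline A$ is a graded subalgebra of $D$. It is therefore a twisted group algebra in degree $0$, so $\gr\overline A$ is standard. By Lemma \ref{lem:canonical}, the algebra $\overline A$ is reduced and its filtration is the canonical one. Moreover
\[
\mathcal M(\Pi,A)\simeq\C_{\overline A},\qquad\ch\gr\overline A=(\dim D)\,h_\Pi.
\]

By Lemma \ref{lem:reduced}, the module category determines $\overline A$ up to conjugation, and conjugation does not change $\ch\gr\overline A$. Since $h_\Pi$ has constant term $1$, the module category determines $h_\Pi$, and hence $\Pi$ by \ref{claim:path}. It then determines $(\C_\Pi)_A$, and so the conjugacy class of $A$, again by Lemma \ref{lem:reduced}.
\end{proof}

\begin{corollary}\label{coro:Hopf}
Let $H$ be a finite-dimensional pointed Hopf algebra whose group $G$ of grouplike elements is abelian, and let $B$ be its diagram. The indecomposable exact module categories over $\Rep H$ are parametrized by the pairs $(\Pi,A)$ of Theorem \ref{teo:main} for $B\#\Bbbk G$.
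\end{corollary}

\begin{proof}
By \cite{An}, $B$ is a Nichols algebra, necessarily of diagonal type. By \cite{AG}, $H$ is a cocycle deformation of $B\#\Bbbk G$, so the category of finite-dimensional $H$-comodules is tensor equivalent to $\C$. This category is Morita equivalent to $\Rep H$, and \cite[Theorem 7.12.11]{EGNO} applies.
\end{proof}

\section{Applications}\label{S5}

\subsection{Small quantum groups}

Let $\g$ be a simple Lie algebra with simple roots $\alpha_i$, Cartan matrix $(a_{ij})$, positive roots $\Phi_+$, root lattice $Q$ and Weyl group $W$. We write $(\alpha_i,\alpha_i)=2d_i$, with $d_i=1$ for short roots. Let $q$ be a root of unity of odd order $\ell>7$, where $\ell$ is prime to $3$ if $\g$ is of type $G_2$. The group of grouplike elements of $u_q(\g)$ is $G=\{K_a\mid a\in Q/\ell Q\}$, and $\omega=1$.

The diagram of $u_q(\g)$ is the Nichols algebra generated by the classes of the $E_i$ and the $F_iK_i$. Thus $\Lambda=Q\oplus Q$. For $\gamma=(a,b)$, the object $Z_\gamma$ has $G$-degree $g_\gamma$ and character $\chi_\gamma$, where
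\[
g_\gamma=K_{a+b},\qquad\chi_\gamma(K_c)=q^{(a-b,c)},\qquad\text{so that}\qquad\chi_\gamma(g_\gamma)=q^{(a,a)-(b,b)}.
\]
All $N_\beta$ equal $\ell$, and the chambers are
\[
\Pi=(w\Phi_+\times0)\cup(0\times w'\Phi_+),\qquad w,w'\in W.
\]
We order $Q$ so that the $\alpha_i$ are positive. We order $\Lambda$ by declaring $(a,b)>0$ if $b>0$, or if $b=0$ and $a>0$.

\begin{claim}\label{claim:facts}
Fix a chamber $\Pi$. Its simple roots are of two kinds: we write $\beta$ for those of the form $(w\alpha_i,0)$, and $\beta'$ for those of the form $(0,w'\alpha_j)$. Note that $\chi_{\beta'}(g_\beta)\chi_\beta(g_{\beta'})=1$. Let $T_1$ and $T_2$ be the free braided Hopf algebras on the generators of the first and of the second kind, and let $\widehat B_1$ and $\widehat B_2$ be their quotients by the quantum Serre elements, which are primitive.

We use the following facts from \cite[Theorems 2.6 and 5.1]{AS}. The algebra $\widehat B_k$ has a PBW basis in homogeneous root vectors $x_\alpha$, which we fix. The $x_\alpha^\ell$ generate a braided Hopf subalgebra $C_k$, which is central because $g_{\ell\alpha}$ and $\chi_{\ell\alpha}$ are trivial. Finally, $B_\Pi$ is the braided tensor product of the two algebras $\widehat B_k/(x_\alpha^\ell)$.
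\end{claim}

\begin{claim}\label{claim:L}
Let $F\leq G$ and $\psi\in H^2(F,\Bbbk^\times)$. We fix a representative of $\psi$ and write $u_h$, $h\in F$, for the basis of $D=\Bbbk_\psi F$. Consider the subgroup
\[
L(F,\psi)=\{\gamma\in\Lambda\mid g_\gamma\in F\text{ and }u_hu_{g_\gamma}=\chi_\gamma(h)u_{g_\gamma}u_h\text{ for all }h\in F\}.
\]
Taking $h=g_\gamma$ shows that
\begin{equation}\label{eq:isotropic}
(a,a)\equiv(b,b)\pmod\ell\qquad\text{for all }(a,b)\in L(F,\psi).
\end{equation}
In particular, no simple root of $\Pi$ lies in $L(F,\psi)$.

The degree of a quantum Serre element does not lie in $L(F,\psi)$ either. Indeed, $(1-a_{ij})\alpha_i+\alpha_j$ has square length $2((1-a_{ij})d_i+d_j)$, and $2\leq(1-a_{ij})d_i+d_j\leq7$.

We call $(i,j)$ \emph{linkable} if $(w\alpha_i,w'\alpha_j)\in L(F,\psi)$. If $(i,j)$ and $(k,n)$ are linkable, polarizing \eqref{eq:isotropic} gives $(\alpha_i,\alpha_k)\equiv(\alpha_j,\alpha_n)\pmod\ell$. By the assumptions on $\ell$, this congruence is an equality. So the linkable pairs form the graph of a partial isometry of the Dynkin diagram.
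\end{claim}

\begin{definition}
Let $\lambda=(\lambda_{\beta\beta'})$ be a family of scalars which vanishes outside the linkable pairs, and let $\mu=(\mu_\alpha)_{\alpha\in\Pi}$ be a family of scalars. We denote by $A_\Pi(F,\psi,\lambda,\mu)$ the algebra generated by $D$ and by elements $y_\gamma$, for $\gamma$ simple in $\Pi$, subject to the quantum Serre relations among the generators of each kind and to
\begin{align}
u_hy_\gamma&=\chi_\gamma(h)\,y_\gamma u_h,\label{eq:r1}\\
y_\beta y_{\beta'}-\chi_{\beta'}(g_\beta)\,y_{\beta'}y_\beta&=\lambda_{\beta\beta'}\,u_{g_{\beta+\beta'}},\label{eq:r2}\\
y_\alpha^\ell&=\mu_\alpha\qquad(\alpha\in\Pi).\label{eq:r3}
\end{align}
Here $y_\alpha$ is obtained from the root vector $x_\alpha$ by substituting the generators. The coaction of $B_\Pi\#\Bbbk G$ is
\begin{equation}\label{eq:coaction}
\rho(u_h)=h\otimes u_h,\qquad\rho(y_\gamma)=x_\gamma\otimes1+g_\gamma\otimes y_\gamma.
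\end{equation}
We say that $(\lambda,\mu)$ is \emph{positive} if $\lambda_{\beta\beta'}=0$ whenever $\beta+\beta'<0$, and $\mu_\alpha=0$ whenever $\alpha<0$.
\end{definition}

The coaction is well defined. In fact, the Serre elements and the left-hand side of \eqref{eq:r2} come from primitive elements which vanish in $B_\Pi$. The elements $y_\alpha^\ell$ are coinvariant because $C_k$ is a Hopf subalgebra whose augmentation ideal vanishes in $B_\Pi$.

\begin{lemma}\label{lem:existence}
The algebra $A_\Pi(F,\psi,\lambda,\mu)$ has dimension $|F|\dim B_\Pi$. If $(\lambda,\mu)$ is positive, it is a positive algebra with socle $D$.
\end{lemma}

\begin{proof}
Let $U$ be the algebra defined by \eqref{eq:r1} and \eqref{eq:r2} only. Use these relations to move the $u_h$ to the right and the $y_\beta$ to the left. The only ambiguities that are not obviously resolvable are $u_hy_{\beta'}y_\beta$, and they resolve because $\lambda$ is supported on linkable pairs. By the diamond lemma, $U=T_1\otimes T_2\otimes D$.

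For a simple root $\gamma$, let $d_\gamma$ be the operator on $T_k$ such that $d_\gamma(b)\otimes x_\gamma$ is the component of $\Delta(b)$ in $T_k\otimes x_\gamma$. For $b$ of degree $\eta$ we have $d_\gamma(ab)=a\,d_\gamma(b)+\chi_\eta(g_\gamma)d_\gamma(a)b$. Induction on the length of a monomial $b$ of degree $\eta$ gives, in $U$,
\begin{align*}
b\,y_{\beta'}-\chi_{\beta'}(g_\eta)\,y_{\beta'}b&=\sum_\beta\lambda_{\beta\beta'}\,d_\beta(b)\,u_{g_{\beta+\beta'}}&&(b\in T_1),\\
y_\beta b-\chi_\eta(g_\beta)\,b\,y_\beta&=\sum_{\beta'}\lambda_{\beta\beta'}\,\chi_{\eta-\beta'}(g_\beta)\,d_{\beta'}(b)\,u_{g_{\beta+\beta'}}&&(b\in T_2).
\end{align*}

Let $I_k\subseteq T_k$ be the ideal generated by the Serre elements and the $x_\alpha^\ell-\mu_\alpha$. It is homogeneous for the grading by $\Lambda/\ell\Lambda$. It is also stable under the $d_\gamma$: the Serre elements are primitive, and $d_\gamma(x_\alpha^\ell)=0$ in $\widehat B_k$ because $\Delta(C_k)\subseteq C_k\otimes C_k$. By the two formulas above, $I_1\otimes T_2\otimes D$ and $T_1\otimes I_2\otimes D$ are ideals of $U$. Hence
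\[
A_\Pi(F,\psi,\lambda,\mu)=T_1/I_1\otimes T_2/I_2\otimes D.
\]
By \ref{claim:facts}, the PBW monomials with exponents less than $\ell$, multiplied by the $u_h$, form a basis.

The same construction works when $\lambda_{\beta\beta'}$ and $\mu_\alpha$ are indeterminates, of degrees $\beta+\beta'$ and $\ell\alpha$. All relations are then homogeneous, so the structure constants of the product and of the coaction are homogeneous polynomials in $\lambda$ and $\mu$. If $(\lambda,\mu)$ is positive, a nonconstant monomial which does not vanish at $(\lambda,\mu)$ has positive degree. Therefore the degrees of the basis elements define a filtration. Its associated graded algebra is $A_\Pi(F,\psi,0,0)=B_\Pi\#D$. The socle contains $D$ and has dimension $|F|$ by Lemma \ref{lem:lift}, so it equals $D$.
\end{proof}

\begin{proposition}\label{pro:list}
Every positive algebra in $\C_\Pi$ is isomorphic to some $A_\Pi(F,\psi,\lambda,\mu)$ with $(\lambda,\mu)$ positive. Two such algebras are conjugate if and only if they have the same $F$, $\psi$ and $\mu$, and their linking parameters $\lambda$ and $\widetilde\lambda$ satisfy
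\begin{equation}\label{eq:equiv}
\widetilde\lambda_{\beta\beta'}=\nu(g_{\beta+\beta'})\,\chi_{\beta+\beta'}(h)\,\lambda_{\beta\beta'}\qquad\text{for all }\beta,\beta',
\end{equation}
for some $\nu\in\widehat G$ and $h\in G$.
\end{proposition}

\begin{proof}
Let $A$ be positive, and fix a filtration as in the definition. By Lemma \ref{lem:lift}, $\soc A$ is a twisted group algebra $D=\Bbbk_\psi F$ whose nonzero elements have filtration degree exactly $0$. By the same lemma, for each simple root $\gamma$ there is $y\in A_{\leq\gamma}$ with $\rho(y)=x_\gamma\otimes1+g_\gamma\otimes y$.

The group $F$ acts on the affine space of these elements by $y\mapsto\chi_\gamma(h)^{-1}u_hyu_h^{-1}$. Averaging, we obtain $y_\gamma\in A_{\leq\gamma}$ satisfying \eqref{eq:r1} and \eqref{eq:coaction}. This element is the only solution of these two conditions in $A$. Indeed, two solutions differ by a multiple of $u_{g_\gamma}$ satisfying \eqref{eq:r1}, whereas $\gamma\notin L(F,\psi)$.

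Let $r$ be a Serre element or the left-hand side of \eqref{eq:r2}, evaluated at the $y_\gamma$, and let $\eta$ be its degree. Then $\rho(r)=g_\eta\otimes r$ and $u_hr=\chi_\eta(h)ru_h$. So $r=0$ if $\eta\notin L(F,\psi)$, and $r\in\Bbbk u_{g_\eta}$ otherwise. By \ref{claim:L}, the Serre relations hold, and \eqref{eq:r2} holds for some $\lambda$ supported on the linkable pairs.

It follows that $\widehat B_k$ maps to $A$. Hence $\rho(y_\alpha^\ell)=1\otimes y_\alpha^\ell$, and $y_\alpha^\ell$ is a scalar $\mu_\alpha$. The left-hand sides of \eqref{eq:r2} and \eqref{eq:r3} lie in $A_{\leq\beta+\beta'}$ and $A_{\leq\ell\alpha}$ respectively. Since $D\cap A_{<0}=0$, the pair $(\lambda,\mu)$ is positive.

We have obtained a morphism $A_\Pi(F,\psi,\lambda,\mu)\to A$ of algebras in $\C_\Pi$. It is injective because its source is reduced, and it is onto by Lemma \ref{lem:existence}.

An isomorphism between two algebras of this family identifies their socles, so they have the same $F$ and $\psi$. It sends $u_h$ to $\nu(h)u_h$ for a character $\nu$ of $F$, which extends to $G$. By the uniqueness proved above, it sends $y_\gamma$ to $y_\gamma$. Thus it preserves $\mu$ and multiplies $\lambda_{\beta\beta'}$ by $\nu(g_{\beta+\beta'})$. Conversely, every $\nu$ defines such an isomorphism. Finally, conjugation by $h\in G$ amounts to rescaling each $y_\gamma$ by $\chi_\gamma(h)^{-1}$. This multiplies $\lambda_{\beta\beta'}$ by $\chi_{\beta+\beta'}(h)^{-1}$ and leaves $\mu$ unchanged.
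\end{proof}

\begin{theorem}\label{teo:uq}
Let $\g$ be a simple Lie algebra and let $q$ be a root of unity of odd order $\ell>7$, prime to $3$ in type $G_2$. The equivalence classes of indecomposable exact module categories over $\Rep u_q(\g)$ are in bijection with the tuples $(w,w',F,\psi,\lambda,\mu)$, where
\begin{itemize}
\item $w,w'\in W$;
\item $F$ is a subgroup of $G\cong Q/\ell Q$ and $\psi\in H^2(F,\Bbbk^\times)$;
\item $\lambda$ is a family of scalars indexed by the pairs $(i,j)$ such that $(w\alpha_i,w'\alpha_j)\in L(F,\psi)$ and $w'\alpha_j\in\Phi_+$, taken modulo the action \eqref{eq:equiv} of the finite group $\widehat G\times G$;
\item $\mu$ is a family of scalars indexed by $(\Phi_+\cap w\Phi_+)\sqcup(\Phi_+\cap w'\Phi_+)$.
\end{itemize}
For the Borel subalgebra $u_q(\mathfrak b)$, the equivalence classes are in bijection with the tuples $(w,F,\psi,\mu)$, where $w$, $F$ and $\psi$ are as above and $\mu\in\Bbbk^{\Phi_+\cap w\Phi_+}$.
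\end{theorem}

\begin{proof}
Combine Corollary \ref{coro:Hopf} with Proposition \ref{pro:list}. For the chosen order, $(w\alpha_i,w'\alpha_j)$ is positive if and only if $w'\alpha_j\in\Phi_+$. For $u_q(\mathfrak b)$ we have $\Lambda=Q$, and the same proofs apply after discarding the generators of the second kind.
\end{proof}

\begin{remark}
Suppose that $\ell$ is prime to the determinant of the matrix $((\alpha_i,\alpha_j))$. Then $\gamma\mapsto(g_\gamma,\chi_\gamma)$ identifies $\Lambda/\ell\Lambda$ with $G\times\widehat G$. By \ref{claim:L}, the degrees of the linkable pairs are part of a basis of $\Lambda$. Hence \eqref{eq:equiv} just says that $\widetilde\lambda_{\beta\beta'}^{\,\ell}=\lambda_{\beta\beta'}^{\,\ell}$ for all $\beta,\beta'$, and the module categories are parametrized by a finite disjoint union of affine spaces. The largest dimension is $\dim\g$, attained for $w=w'=1$, $F=G$ and $\psi=1$. For $u_q(\mathfrak b)$, the affine spaces with a given $(F,\psi)$ have the dimensions of the Bruhat cells of the flag variety.
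\end{remark}

\subsection{The case of rank one}

\begin{example}
Let $\g=\mathfrak{sl}_2$, with simple root $\alpha$ and $W=\{1,s\}$. Here $G$ is cyclic, so $\psi=1$. One has $(\alpha,\alpha)\in L(F,1)$ if and only if $F=G$, and $(-\alpha,\alpha)\in L(F,1)$ if and only if $F=1$. The affine spaces of Theorem \ref{teo:uq} have the following dimensions.
\[
\begin{array}{c|cccc}
(w,w')&(1,1)&(s,1)&(1,s)&(s,s)\\\hline
F=G&3&1&1&0\\
F=1&2&2&1&0\\
1\neq F\neq G&2&1&1&0
\end{array}
\]
This is the case previously studied in \cite{Mo1,NSS}. For $u_q(\mathfrak b)$, which is a Taft algebra, we obtain one affine line and one point for each subgroup $F$, in agreement with \cite{EO}.
\end{example}

\begin{thebibliography}{EGNO}

\bibitem[AM]{AM} N. Andruskiewitsch and M. Mombelli, \emph{On module categories over finite-dimensional Hopf algebras}, J. Algebra \textbf{314} (2007), 383--418.

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{On the classification of finite-dimensional pointed Hopf algebras}, Ann. of Math. \textbf{171} (2010), 375--417.

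\bibitem[An]{An} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. \textbf{683} (2013), 189--251.

\bibitem[AG]{AG} I. Angiono and A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II: all liftings are cocycle deformations}, Selecta Math. \textbf{25} (2019).

\bibitem[AP]{AP} A. Ardizzoni and A. Pavarin, \emph{Bosonization for dual quasi-bialgebras and preantipode}, arXiv:1111.4325.

\bibitem[BLS]{BLS} A. Barvels, S. Lentner and C. Schweigert, \emph{Partially dualized Hopf algebras have equivalent Yetter-Drinfel'd modules}, J. Algebra \textbf{430} (2015).

\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. \textbf{205}, Amer. Math. Soc., 2015.

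\bibitem[EO]{EO} P. Etingof and V. Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. \textbf{4} (2004), 627--654.

\bibitem[EL]{EL} S. Evens and J.-H. Lu, \emph{On the variety of Lagrangian subalgebras, II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006).

\bibitem[GM]{GM} A. Garc\'ia Iglesias and M. Mombelli, \emph{Representations of the category of modules over pointed Hopf algebras over $\mathbb S_3$ and $\mathbb S_4$}, Pacific J. Math. \textbf{252} (2011).

\bibitem[He]{He} I. Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of diagonal type}, Invent. Math. \textbf{164} (2006), 175--188.

\bibitem[HS1]{HS1} I. Heckenberger and H.-J. Schneider, \emph{Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid}, Israel J. Math. \textbf{197} (2013).

\bibitem[HS2]{HS2} I. Heckenberger and H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr. \textbf{247}, Amer. Math. Soc., 2020.

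\bibitem[Ka]{Ka} E. Karolinsky, \emph{A classification of Poisson homogeneous spaces of complex reductive Poisson-Lie groups}, Banach Center Publ. \textbf{51} (2000).

\bibitem[LP]{LP} S. Lentner and J. Priel, \emph{Three natural subgroups of the Brauer-Picard group of a Hopf algebra with applications}, Bull. Belg. Math. Soc. Simon Stevin \textbf{24} (2017).

\bibitem[LL]{LL} B. Li and G. Liu, \emph{Reflection of Nichols algebras over coquasi-Hopf algebras}, arXiv:2512.04560.

\bibitem[Li]{Li} K. Li, \emph{Partially dualized quasi-Hopf algebras reconstructed from dual tensor categories to finite-dimensional Hopf algebras}, arXiv:2309.04886.

\bibitem[Maj]{Maj} S. Majid, \emph{Tannaka-Krein theorem for quasi-Hopf algebras and other results}, Contemp. Math. \textbf{134} (1992), 219--232.

\bibitem[Mas]{Mas} A. Masuoka, \emph{Abelian and non-abelian second cohomologies of quantized enveloping algebras}, J. Algebra \textbf{320} (2008), 1--47.

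\bibitem[Mo1]{Mo1} M. Mombelli, \emph{Module categories over pointed Hopf algebras}, Math. Z. \textbf{266} (2010), 319--344.

\bibitem[Mo2]{Mo2} M. Mombelli, \emph{Representations of tensor categories coming from quantum linear spaces}, J. Lond. Math. Soc. \textbf{83} (2011), 19--35.

\bibitem[NSS]{NSS} D. Nakamura, T. Shibata, K. Shimizu et al., \emph{Exact module categories over $\Rep(u_q(\mathfrak{sl}_2))$}, preprint, 2025.

\bibitem[Ne]{Ne} C. Negron, \emph{Twists of quantum Borel algebras}, J. Algebra \textbf{503} (2018).

\bibitem[Sk]{Sk} S. Skryabin, \emph{Projectivity and freeness over comodule algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2597--2623.

\end{thebibliography}

\end{document}
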